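\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathsf D}
\newcommand{\G}{\mathsf G}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\newcommand{\Ri}{\mathrm{Ri}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Sharp criteria for the hydrostatic approximation]{Well-posedness of the hydrostatic Euler-Boussinesq equations and validity of hydrostatic limit: sharp spectral criteria}
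\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the hydrostatic approximation of the two-dimensional inviscid Euler-Boussinesq equations is correct in finite regularity. We consider a class of stably stratified, non-parallel data whose Richardson number may be arbitrarily small away from the walls. The hydrostatic system is well-posed in Sobolev spaces near such a datum if and only if its vertical columns satisfy a Penrose-type condition at wavenumber zero. The hydrostatic limit holds, with rate $\eps^2$, if and only if they satisfy it at every wavenumber. The strict Miles-Howard criterion is sufficient for both properties and necessary for neither. Finally, we find an open set of data for which the hydrostatic system is well-posed although the hydrostatic limit fails.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

After rescaling, an inviscid stratified fluid in a channel of aspect ratio $\eps$ obeys
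\begin{equation}\label{EB}\tag{EB$_\eps$}
\begin{aligned}
\p_t\varrho+u\p_x\varrho+v\p_z\varrho&=0,\\
\p_tu+u\p_xu+v\p_zu+\p_xp&=0,\\
\eps^2(\p_tv+u\p_xv+v\p_zv)+\p_zp+\varrho&=0,\\
\p_xu+\p_zv&=0,
\end{aligned}
\end{equation}
in $\Omega=\T\times(-1,1)$, with $v=0$ at $z=\pm1$. The case $\eps=0$ is the hydrostatic Euler-Boussinesq system (hEB), the inviscid core of large-scale ocean models. The flux $\int_{-1}^1u\,dz$ is independent of $(t,x)$, and a Galilean transformation makes it zero. A \emph{datum} is a pair $V=(\varrho,u)$ with zero flux. It determines $v$.

Bianchini, Coti Zelati and Ertzbischoff \cite{BCZE} constructed a stably stratified shear flow near which (hEB) is ill-posed in Sobolev spaces and the limit $\eps\to0$ fails. They left the positive theory in finite regularity open. They also conjectured that the Miles-Howard criterion is the counterpart of the Penrose condition for plasmas, and asked whether every profile violating it behaves like theirs. This leads to two questions.
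\begin{enumerate}
\item[(Q1)] Near which data is (hEB) well-posed in Sobolev spaces?
\item[(Q2)] Near which data do the solutions of \eqref{EB} converge to those of (hEB)?
\end{enumerate}
We answer both by necessary and sufficient conditions, within a large class of data. The two answers turn out to be different.

\subsection{Main results}

The \emph{column} of a datum at $x\in\T$ is the pair $U=u(x,\cdot)$, $N^2=-\p_z\varrho(x,\cdot)$. Its Richardson number is $\Ri=N^2/|U'|^2$. We write its Taylor-Goldstein equation, with phase speed $c$ and wavenumber $\kappa\ge0$, as
\begin{equation}\label{TG}
\eta'=(U-c)^{-2}q,\qquad q'=\big(\kappa^2(U-c)^2-N^2\big)\eta .
\end{equation}
For $\Im c>0$ let $E_x(c,\kappa)=\eta(1)$, where $(\eta,q)(-1)=(0,1)$. The zeros of $E_x$ in this half-plane are the \emph{growing modes} of the column. A real $c$ is \emph{regular} if $c\ne U(\pm1)$ and $U'\neq0$ at the points of $U^{-1}(c)$, which are called critical layers. When $N^2>0$, the function $E_x$ extends continuously to regular $c$ (Lemma \ref{transfer}).

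\begin{Def}\label{adm}
A smooth datum with $N^2>0$ on $\overline\Omega$ is \emph{admissible} if there are a compact set $Z$ and an open set $Z'$, with $Z\subset Z'\subset(-1,1)$, such that for all $x$:
\begin{enumerate}
\item[(A1)] $\Ri>1/4$ at every $z\in[-1,1]\setminus Z$;
\item[(A2)] $\p_zu(x,z)\ne0$ for $z\in Z'$;
\item[(A3)] $u(x,z)\notin u(x,Z)$ for $z\in[-1,1]\setminus Z'$.
\end{enumerate}
For such a datum, the stability condition at wavenumber $\kappa$ is
\begin{equation}\label{S}\tag{S$_\kappa$}
E_x(c,\kappa)\neq0\quad\text{for all }x\in\T\text{ and all }c\in\{\Im c>0\}\cup u(x,Z).
\end{equation}
\end{Def}

Every smooth, stably stratified datum with $\p_zu\neq0$, and with $\Ri>1/4$ on the two walls, is admissible, however small $\Ri$ is inside. So is every such datum with $\Ri>1/4$ everywhere, monotone or not (take $Z=Z'=\emptyset$). Admissible data need not be close to a shear flow.

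\begin{Def}\label{wp}
Let $V_*$ be a smooth datum, $\mathcal E\subset[0,1]$ and $Q_T=(0,T)\times\Omega$. \emph{Uniform bounds hold near $V_*$ for $\eps\in\mathcal E$} if there are $T>0$, integers $s_0,\ell$ and an $H^{s_0}$ neighborhood $\mathcal O$ of $V_*$ with the following property. For every integer $s\ge s_0$, the data in a bounded subset of $\mathcal O\cap H^{s+\ell}(\Omega)$ launch solutions $V^\eps$ of \eqref{EB} that are bounded in $H^s(Q_T)$, independently of $\eps\in\mathcal E$.

The system (hEB) is \emph{well-posed near $V_*$} if this holds for $\mathcal E=\{0\}$, the solutions are unique in $H^{s_0}(Q_T)$, and the solution map is Lipschitz on these bounded sets. \emph{The hydrostatic limit holds near $V_*$} if uniform bounds hold for $\mathcal E=[0,1]$ and $V^\eps\to V^0$ in $H^s(Q_T)$.
\end{Def}

Our first result answers (Q1).

\begin{Thm}\label{main1}
For an admissible datum $V_*$, the following are equivalent.
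\begin{enumerate}
\item[(a)] The system \textup{(hEB)} is well-posed near $V_*$.
\item[(b)] The datum $V_*$ satisfies \textup{(S$_0$)}.
\item[(c)] In some $C^\infty$ neighborhood of $V_*$, no column has a growing mode with $\kappa=0$.
\end{enumerate}
\end{Thm}

Our second result answers (Q2).

\begin{Thm}\label{main2}
For an admissible datum $V_*$, the following are equivalent.
\begin{enumerate}
\item[(a)] The hydrostatic limit holds near $V_*$.
\item[(b)] The datum $V_*$ satisfies \eqref{S} for every $\kappa\ge0$.
\item[(c)] In some $C^\infty$ neighborhood of $V_*$, no column has a growing mode with any $\kappa\geq0$.
\end{enumerate}
In that case, for any two data in a bounded subset of $\mathcal O\cap H^{s+\ell}$,
\begin{equation}\label{rate}
\|V^\eps-V^0\|_{H^s(Q_T)}\le C\big(\eps^2+\|V^\eps(0)-V^0(0)\|_{H^{s+\ell}(\Omega)}\big).
\end{equation}
\end{Thm}

Miles and Howard \cite{Mi,Ho} proved that a column with $\Ri\ge1/4$ has no growing mode. Hence all the properties above hold if $\Ri>1/4$ everywhere. The last theorem shows that this criterion is far from necessary, and that the two stability conditions really differ.

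\begin{Thm}\label{main3}
\begin{enumerate}
\item[(i)] For every $R\in(0,1/4)$ and every small $\delta>0$, there is an admissible shear flow with $\Ri=R$ for $|z|\le1-\delta$ near which \textup{(hEB)} is well-posed and the hydrostatic limit holds.
\item[(ii)] There is a $C^\infty$-open set of admissible data, containing shear flows, near each of which \textup{(hEB)} is well-posed but the hydrostatic limit does not hold.
\end{enumerate}
\end{Thm}

\begin{Rem}
The shear flows in (ii) have growing modes for an interval of positive wavenumbers. By \cite[Theorem 1.1 and Remark 1.6]{BCZE}, for all $p$ and $k$ some solutions of \eqref{EB} then start $\eps^k$-close to the flow in $H^p$, and reach an $L^2$ distance of order one in time $O(\eps|\log\eps|)$. By Theorem \ref{main1}, for large $p$ the hydrostatic solutions with the same data stay $O(\eps^k)$-close on $[0,T]$. Thus a hydrostatic model can be well-posed and still give a wrong prediction.
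\end{Rem}

\begin{Rem}
The indices $s_0$ and $\ell$ depend on $V_*$ and are not optimized. The positive results do not cover $\Ri\le1/4$ on a wall, nor a layer with $\Ri\le1/4$ that moves at a non-regular speed. The obstruction caused by a growing mode (Proposition \ref{nec}) needs no admissibility, and applies to any smooth datum.
\end{Rem}

\subsection{Main difficulties and context}

\subsubsection*{Cauchy theory}
Recovering $v$ and $\p_xp$ in (hEB) costs a horizontal derivative, and the physical energy does not symmetrize the resulting terms in the presence of shear. Analytic solutions are constructed in \cite{KTVZ}. A Sobolev theory with an added isopycnal diffusivity is given in \cite{BD}. Even at rest, the second Picard iterate loses a derivative \cite{LD}. For constant density, convexity of $u$ gives well-posedness \cite{Br,MW}, and growing modes give ill-posedness \cite{Re,HKN}.

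\subsubsection*{Hydrostatic limit}
For homogeneous convex flows the limit is justified in \cite{Gr,MW}. For stratified flows without diffusion, the lifespans in \cite{DLS,Fr} are uniform when the shear and the amplitude are $O(\eps)$. The quasineutral limit of Han-Kwan and Rousset \cite{HKR}, which holds under a pointwise Penrose condition, is the model for our statements.

\subsubsection*{Critical layers}
In \cite{HKR} the coupling acts through velocity averages. Here it changes the singularity at a critical layer, where $\eta\sim(U-c)^{-1/2\pm\beta}$ with $\beta^2=1/4-\Ri$. Around a fixed shear flow, these exponents govern linear inviscid damping \cite{BCZD,CZN,EN}. Around a non-parallel flow there is a further difficulty. When $\Ri<1/4$, absolute bounds on the lower-order terms near the layer lose a positive power of the horizontal frequency. Spectral stability therefore gives no Sobolev estimate by direct perturbation. Moreover, real eigenvalues outside the range of $U$ are in general present, so a uniform resolvent bound up to the real axis is not available.

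\subsection{Strategy of the proof and organization of the paper}

Section \ref{secTG} studies \eqref{TG}. We prove a polynomial resolvent bound under \eqref{S}, and show that a neutral mode with a critical layer can always be destabilized.

Section \ref{secLin} contains the main linear estimate. We first turn Howard's multiplier \cite{Ho} into a function of the material derivative. We modify it so that $\Ri>1/4$ is needed only at the critical layers, and an error remains only at critical layers in $Z$. There the shear carries the vertical frequency in one direction. An escape function, in the spirit of \cite{DZ}, shows that the solution has essentially no spectrum on the incoming side. It is therefore almost holomorphic on one side of the real axis. This allows us to use Lin's rule \cite{Lin,BB} of passing around the critical layer, although the flow is neither analytic nor parallel. On the deformed contour, the coefficients can be frozen and \eqref{S} applies.

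Section \ref{secNL} deduces the nonlinear results by the Nash-Moser theorem. Section \ref{secNec} proves necessity, following an idea of M\'etivier \cite{Me}. The profiles of Theorem \ref{main3} are constructed in Appendix \ref{app}.

\section{The Taylor-Goldstein equation near critical layers}\label{secTG}

In Sections \ref{secTG}--\ref{secNL} we fix an admissible datum $V_*=(\varrho_*,u_*)$. The pair $(\mathcal E,\mathcal K)$ is either $(\{0\},\{0\})$ or $([0,1],[0,\infty))$.

We need \eqref{TG} with complex coefficients and sources:
\begin{equation}\label{TGp}
\eta'=Jw^{-2}q+f_1,\qquad q'=(\kappa^2Jw^2-b)\eta+f_2,\qquad y\in[-1,1].
\end{equation}
Let $(U,N^2)$ be a column, and let $c$ be regular or satisfy $\Im c>0$. For $0<\upsilon\le1$, we call $(w,J,b)$ a \emph{$(\delta,\upsilon)$-perturbation} if
\[
\|(w,J,b)-(U-c,1,N^2)\|_{C^2}\le\delta,\qquad |w|\ge\upsilon,\qquad \Im w<0\text{ wherever }\Re w=0 .
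\]
At a critical layer $z_j$ we set
\[
M_j=\begin{pmatrix}1/2&1/U'\\-N^2/U'&-1/2\end{pmatrix}(z_j),\qquad M_j^2=\beta_j^2I,\qquad \beta_j^2=\tfrac14-\Ri(z_j).
\]
Since $\Ri>0$, we have $|\Re\beta_j|<1/2$.

\begin{Lem}\label{transfer}
As $\delta\to0$, the transfer matrix of \eqref{TGp} between two non-critical points converges, uniformly in $\upsilon$ and locally uniformly in $\kappa$. The limit solutions are the solutions of \eqref{TG} for which
\[
(U-c)^{-M_j}\big((U-c)^{1/2}\eta,\ (U-c)^{-1/2}q\big)
\]
has the same limit $\xi_j$ from both sides of each $z_j$, where $\arg(U-c)\in\{0,-\pi\}$. In particular, $E_x$ extends to regular $c$, continuously in $c$, $\kappa$ and the column.
\end{Lem}

\begin{proof}
Only the critical layers need attention. Near $z_j$, the function $\Re w$ has a single zero $y_j$, and $|w|\gtrsim|y-y_j|+|w(y_j)|$. Also, $w$ has a continuous argument in $(-3\pi/2,\pi/2)$. For $f=0$, the vector $\mathbf v=(w^{1/2}\eta,w^{-1/2}q)$ solves
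\begin{equation}\label{Fuchs}
\mathbf v'=\frac{w'}{w}M(y)\mathbf v+\begin{pmatrix}0&0\\ \kappa^2Jw&0\end{pmatrix}\mathbf v,\qquad M=\begin{pmatrix}1/2&J/w'\\-b/w'&-1/2\end{pmatrix}.
\end{equation}
We have $M(y)-M(y_j)=O(|w|)$ and $M(y_j)\to M_j$. Hence $w^{-M(y_j)}\mathbf v$ solves a linear system whose matrix is $O(|y-y_j|^{-\theta})$ for some $\theta<1$. This matrix converges almost everywhere, and thus in $L^1$, as $\delta\to0$. The claims follow.
\end{proof}

\begin{Prop}\label{res}
Consider a compact set of pairs $(x,c)$, where $c$ is regular for the column at $x$ or $\Im c>0$. Suppose that $E_x(c,\kappa)\ne0$ for these pairs and all $\kappa\in\mathcal K$. Then there are $\delta_*,C_*>0$ such that, for every $(\delta_*,\upsilon)$-perturbation and every $\kappa\in\mathcal K$, the solutions of \eqref{TGp} with $\eta(\pm1)=0$ satisfy
\[
\|(\eta,q)\|_{L^\infty}\le C_*\big(\langle\kappa\rangle/\upsilon\big)^{C_*}\|(f_1,f_2)\|_{L^2}.
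\]
For large $\kappa$, this holds with no assumption on $E_x$.
\end{Prop}

\begin{proof}
By compactness we work near one pair. For bounded $\kappa$, Gr\"onwall's lemma in \eqref{Fuchs} bounds all transfer matrices by $C\upsilon^{-C}$. By Lemma \ref{transfer}, the analogue of $E_x$ for \eqref{TGp} stays away from zero. Variation of constants gives the bound.

Now let $\kappa$ be large. The function $\varphi=w\eta$ solves
\begin{equation}\label{phi}
(J^{-1}\varphi')'-\kappa^2J\varphi+w^{-2}\big(b-w(J^{-1}w')'\big)\varphi=\tilde f:=w^{-1}\big(f_2+(J^{-1}w^2f_1)'\big).
\end{equation}
Fix a large $L$, and let $\mathrm d(y)$ be $\kappa$ times the distance from $y$ to those $y_j$ with $\kappa|w(y_j)|\le L$. Where $\mathrm d\ge L$, the last coefficient in \eqref{phi} is at most $\kappa^2/4$ in modulus. On each component of $\{\mathrm d\le2\}$ the transfer matrices are $O((\kappa/\upsilon)^C)$. Subtracting a cutoff of a particular solution there, we may assume that $f=0$ on $\{\mathrm d\le1\}$. It then suffices to prove, with norms in the variable $\kappa y$,
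\[
\|\varphi\|_{H^1(\mathrm d\ge1/2)}\le C\|\kappa^{-2}\tilde f\|_{H^{-1}}\qquad\text{for $\kappa$ large and $\delta$ small.}
\]

Suppose instead that, along a sequence with $\kappa\to\infty$ and $\delta\to0$, the norm on the left is $1$ and the norm on the right tends to $0$. Use the energy identity with a cutoff supported in $\{\mathrm d\ge L\}$, together with local estimates for \eqref{phi}. They show that the $L^2$ norm of $\varphi$ on $\{1/2\le \mathrm d\le L+2\}$ stays bounded below. So for some $j$, in the variable $Y=\kappa(y-y_j)$, a subsequence converges to a nonzero solution $\varphi\in H^1(|Y|\ge1/2)$ of
\[
\varphi''-\varphi+\Ri(z_j)(Y-Y_0)^{-2}\varphi=0,\qquad Y_0\in i\R,\quad U'(z_j)\Im Y_0\ge0 .
\]
By the proof of Lemma \ref{transfer}, its two halves are analytic continuations of each other through the half-plane $U'(z_j)\Im Y<0$. Decay at $+\infty$ makes $\varphi$ a multiple of $(Y-Y_0)^{1/2}K_{\beta_j}(Y-Y_0)$. The modified Bessel function satisfies $K_\beta(Y)\sim(\pi/2Y)^{1/2}e^{-Y}$ for $|\arg Y|<3\pi/2$. Hence $\varphi$ grows at $-\infty$, a contradiction.
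\end{proof}

\begin{Prop}\label{neutral}
Suppose that $E_x(c,\kappa)=0$ for a regular $c\in u_*(x,[-1,1])$. Then there are perturbations of $N^2$, arbitrarily small in $C^\infty$, for which the column has a growing mode at the same $\kappa$.
\end{Prop}

\begin{proof}
Let $(\eta,q)$ be the limit solution that defines $E_x$. All transfer matrices have determinant one. If $N^2$ is replaced by $N^2+\theta\phi$, with $\phi$ real and supported away from the critical layers, it follows that $\p_\theta E_x$ at $\theta=0$ is a fixed nonzero multiple of $\int\phi\eta^2$.

Suppose first that $\eta^2$ is not real everywhere. It is real and nontrivial near $z=-1$. We can therefore choose $\phi_1,\phi_2$ so that $(\theta_1,\theta_2)\mapsto E_x(c,\kappa)\in\mathbb C$ is a local diffeomorphism at $0$. The map with $c+i\delta$ in place of $c$ converges uniformly to this one as $\delta\downarrow0$. By degree theory it has zeros that tend to $0$, as required.

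Suppose now that $\eta^2$ is real everywhere. Then $\eta$ is real or imaginary on each side of each $z_j$. So each of the vectors $\xi_j$ and
\begin{equation}\label{jump}
e^{-i\pi M_j}\xi_j=\cos(\pi\beta_j)\,\xi_j-i\,\frac{\sin(\pi\beta_j)}{\beta_j}\,M_j\xi_j
\end{equation}
is real or imaginary. Both $\cos(\pi\beta_j)$ and $\sin(\pi\beta_j)/\beta_j$ are positive. Hence $M_j\xi_j=0$ and $\beta_j=0$, for every $j$.

Lower $N^2$ slightly near each $z_j$, so that $\beta_j>0$. The new $M_j$ has a real eigenvector close to the old kernel. The corresponding local solution is close to a multiple of $\eta$ away from $z_j$, and on each side it is a multiple of a real solution. The critical layers cut $(-1,1)$ into intervals. On each interval we now have two real solutions, one issued from each end, where at a wall we take the solution that vanishes there. Their Wronskian is small. Its derivative with respect to a suitable change of $N^2$ inside the interval is nonzero, by the formula above. A further small change therefore makes it vanish. The local solutions then patch together into a new zero of $E_x$ at $(c,\kappa)$. Since $\beta_j\neq0$, the first case applies to it.
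\end{proof}

\section{Linear estimates around a non-parallel flow}\label{secLin}

We work on $\R_t\times\T_x\times(-1,1)_y$, with dual variables $(\tau,k,m)$. For $\gamma\ge1$ and $\nu\in[0,1]$, set
\[
\lambda=(\gamma^2+\tau^2+k^2)^{1/2},\quad \Gamma=\gamma+\nu\lambda^2,\quad \D=\Gamma+\p_t+\bar u\p_x,\quad\nabla_\eps=(\p_y,\eps\p_x),\quad\nabla_\gamma=(\gamma,\p_t,\p_x).
\]
Functions of the dual variables act as Fourier multipliers, and $\mathcal H^s$ has the norm $\|f\|_s=\|\lambda^sf\|_{L^2}$. The parameter $\gamma$ comes from a weight $e^{-\gamma t}$, and $\nu$ is a regularization. In Section \ref{secNL} the linearized equations are reduced to
\begin{equation}\label{lin}
\begin{gathered}
\nabla_\eps\cdot\big[\G(\D\nabla_\eps\psi-S\p_x\psi\,e_1)-f'\big]=\p_xr,\qquad \D r+b\,\p_x\psi=f'',\qquad\psi_{|y=\pm1}=0,\\
(f',f'')=\mathcal B\bU+F,\qquad \bU=(\nabla_\eps\psi,r),\qquad\mathcal B=B_0+\nu B_1\cdot\nabla_\gamma .
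\end{gathered}
\end{equation}
Here $S=\p_y\bar u$, $e_1=(1,0)$, and $\G=\operatorname{diag}(J^{-1},J)+\eps\G_1$ is symmetric. The unknowns $\psi$ and $r$ may have several components, coupled through the arbitrary matrices $B_0,B_1$. All coefficients are real, and bounded together with their derivatives. We assume
\begin{equation}\label{close}
\sup_t\big\|(\bar u-u_*,\ J-1,\ b+\p_z\varrho_*,\ \G_1)\big\|_{C^2(\overline\Omega)}\le\delta_0 .
\end{equation}

\begin{Thm}\label{linthm}
Let $V_*$ satisfy \eqref{S} for $\kappa\in\mathcal K$. There are $\delta_0>0$ and an integer $d$, depending only on $V_*$, such that under \eqref{close} every solution with $\bU\in\mathcal H^{d+2}$ satisfies
\[
\|\bU\|_{-1}\le C\|F\|_d\qquad\text{for }\gamma\ge C,\quad \eps\in\mathcal E,\quad \nu\in[0,1].
\]
The constant $C$ depends only on $V_*$, the number of components and the $C^d$ norms of the coefficients.
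\end{Thm}

By mollifying in $(t,x)$ and letting $\nu\to0$, we may assume that $\bU,F\in\mathcal H^\infty$ and $\nu>0$. The constants $C_0,c_0,c_1,c_2$ will depend only on $V_*$ and on fixed cutoffs. Other constants may depend on finitely many derivatives of the coefficients, and $\gamma$ is large compared with all of them.

We write $\Psi^s$ for the pseudodifferential operators in $(t,x)$ whose symbols satisfy $|\p_{t,x}^\beta\p_{\tau,k}^\alpha a|\lesssim\lambda^{s-|\alpha|}$, uniformly in $y,\gamma,\nu,\eps$. Note that $|\p^\alpha\Gamma|\lesssim\Gamma\lambda^{-|\alpha|}$ and $\Gamma^{-1}\mathcal B\in\gamma^{-1}\Psi^0$. The commutator of $\D$ with a coefficient has the same form as $\mathcal B$.

\subsubsection*{Step 1 - A localized Miles-Howard inequality}
Set
\[
A=-i\Gamma^{-1}(\p_t+\bar u\p_x),\qquad \mathsf T=1+iA=\Gamma^{-1}\D,\qquad\mathsf X=\Gamma^{-1}\p_x,\qquad A_0=\tfrac12(A+A^*),
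\]
and $|f|_s=\|\langle A_0\rangle^sf\|_0$. The operator $A$ is bounded because $\nu>0$. Uniformly in $\nu$, we have $A\in\gamma^{-1}\Psi^1$ and $A-A_0\in\gamma^{-1}\Psi^0$.

\begin{Lem}\label{MH}
Let $\chi\in C_c^\infty(Z';[0,1])$ equal $1$ near $Z$. If $\delta_0$ is small, then
\[
|\bU|_{-1/2}\le C_0|\chi r|_{-3/2}+C\|F\|_0 .
\]
\end{Lem}

\begin{proof}
\emph{Calculus.} Say that an operator has \emph{degree} $s$ if it is bounded from $|\cdot|_{s'+s}$ to $|\cdot|_{s'}$, for $s'$ in a fixed large interval. Write $P\equiv_sP'$ if $P-P'$ has degree $s$ and norm $O(1/\gamma)$. Since $[A_0,\Psi^0]$ and $A_0\Psi^{-1}$ lie in $\gamma^{-1}\Psi^0$, every $Q\in\Psi^0$ has degree $0$, and $\Psi^{-1}\equiv_{-1}0$. The norm of $Q$ is at most an absolute multiple of its $L^2$ norm, plus $O(1/\gamma)$.

Let $\phi(\zeta)$ be holomorphic and $O(\langle\zeta\rangle^s)$ in a region $|\Im\zeta|<2\theta\langle\Re\zeta\rangle$, where $-1\le s<0$. For $A',A''\in A_0+\gamma^{-1}\Psi^0$, denote the resolvents by $R'=(\zeta-A')^{-1}$ and $R''$, and let $R_0=(\zeta-A_0)^{-1}$. Define $\phi(A')$ by the Cauchy integral over $|\Im\zeta|=\theta\langle\Re\zeta\rangle$. Then
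\begin{equation}\label{calc}
\phi(A')\equiv_{s-1}\phi(A_0),\qquad[Q,\phi(A_0)]\equiv_{s-1}0,\qquad\frac1{2\pi i}\int\phi\,R'QR''\,d\zeta\equiv_{s-2}\phi'(A_0)Q .
\end{equation}
Indeed, on the contour each resolvent has degree $-1$ with norm $O(1)$, and degree $0$ with norm $O(1/|\zeta|)$. Apply repeatedly the identities
\[
R'=R_0+R_0(A'-A_0)R',\qquad QR_0=R_0Q+R_0[Q,A_0]R_0 .
\]
Each correction carries a factor $1/\gamma$ and one more resolvent. After finitely many steps, each term either has at least five resolvents or has the form $R_0^{j+1}Q'$. The former have degree $-4$ after integration, and the latter integrate to $\phi^{(j)}(A_0)Q'/j!$. This proves \eqref{calc}. Its first two relations extend to $s=0$ by factoring out $1+i\zeta$.

\emph{The multiplier.} For small $\theta_0>0$ and large $L$, let
\[
K=\Big(\frac{1+\zeta^2}{1+\zeta^2/L^2}\Big)^{\theta_0},\qquad\mu=\frac{1+iK\zeta}{\sqrt{1+K^2\zeta^2}},\qquad g=\frac{\mu}{1+i\zeta}.
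\]
Howard's multiplier corresponds to $K=1$. For real $\zeta$, put
\[
\alpha_1^2=\Re\big((1-i\zeta)g\big)=\frac{1+(2K-1)\zeta^2}{(1+\zeta^2)\sqrt{1+K^2\zeta^2}},\qquad\alpha_2^2=\Re\mu,\qquad\varpi=\frac{i(1-i\zeta)\mu'}{\alpha_1\alpha_2}.
\]
These functions extend holomorphically to a region as above, and $\alpha_1,\alpha_2\sim\langle\zeta\rangle^{-1/2}$. A computation gives
\[
|\varpi|^2=\Big(1+\frac{\zeta K'}K\Big)^2\cdot\frac{K^2(1+\zeta^2)}{1+K^2\zeta^2}\cdot\frac{1+\zeta^2}{1+(2K-1)\zeta^2}.
\]
The three factors are at most $(1+2\theta_0)^2$, $\min\{(1+\zeta^2)^{2\theta_0},1+\zeta^{-2}\}$ and $1$, respectively. Choosing first $\theta_0$ and then $L$, we can therefore make
\begin{equation}\label{small}
\sup_\R|\varpi|-1\quad\text{and}\quad|\varpi(\pm\infty)|=(2L^{2\theta_0}-1)^{-1/2}\quad\text{as small as we wish.}
\end{equation}

\emph{The identity.} Let $\eta=r/b$, $\mathbf v=\nabla_\eps\psi+S\eta e_1$ and $\mathcal R=\gamma^{-1}|\bU|_{-1/2}+\|F\|_0$. Write $O_s$ for a term whose $|\cdot|_s$ norm is $O(\mathcal R)$. Divide \eqref{lin} by $\Gamma$, and use the second equation to replace $S\p_x\psi$ in the first. This gives
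\begin{equation}\label{red}
\nabla_\eps\cdot(\mathsf T\G\mathbf v+O_{-1/2})=\mathsf X(b\eta),\qquad\mathsf X\psi=-\mathsf T\eta+O_{-1/2}.
\end{equation}
We test the first equation with $g(A)\psi$, which vanishes on the walls. We have
\[
\p_xA=A'\p_x,\qquad\mathsf XA=A''\mathsf X,\qquad[\p_y,A]=-i(S+\Psi^{-1})\mathsf X,
\]
where $A'=A-i\Gamma^{-1}(\p_x\bar u)$ and $A''=\Gamma^{-1}A'\Gamma$. Also $i\mu'=i(1+i\zeta)g'-g$. Hence \eqref{calc} and the second equation of \eqref{red} yield
\[
\nabla_\eps\big(g(A)\psi\big)=g(A_0)\mathbf v+i\mu'(A_0)S\eta e_1+O_{3/2},\qquad\mathsf Xg(A)\psi=-\mu(A_0)\eta+O_{1/2}.
\]
Let $\mathbf a_1=\alpha_1(A_0)\mathbf v$ and $a_2=\alpha_2(A_0)\eta$. Taking real parts and using \eqref{calc} again, we find
\begin{equation}\label{quad}
\langle\G\mathbf a_1,\mathbf a_1\rangle+\langle ba_2,a_2\rangle+\Re\langle\G\mathbf a_1,\varpi(A_0)Sa_2\,e_1\rangle\lesssim\mathcal R\,|\bU|_{-1/2}+\mathcal R^2 .
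\end{equation}
By (A1) and \eqref{close}, $|(1-\chi)S|\le2(1-2c_0)\sqrt b$ for some $c_0>0$. Split $S=(1-\chi)S+\chi S$, and use $|\varpi|\le|\varpi(\infty)|+C_0\langle\zeta\rangle^{-1}$ on the second part. With \eqref{small}, this gives
\[
\|\varpi(A_0)Sa_2\|_0\le2(1-c_0)\|\sqrt b\,a_2\|_0+C_0|\chi r|_{-3/2}.
\]
Since $\G$ is close to $I$, the left side of \eqref{quad} is at least $C_0^{-1}|\bU|_{-1/2}^2-C_0|\chi r|_{-3/2}^2$. The lemma follows.
\end{proof}

If $Z=\emptyset$, this already proves Theorem \ref{linthm}. The remaining steps control $\chi r$.

\subsubsection*{Step 2 - Reduction to bounded phase speeds}
Call a function $f$ \emph{negligible} if for every $n$ there is $d_n$ such that
\begin{equation}\label{negl}
\|f\|_n\le C_n\big(\|F\|_{d_n}+\|\bU\|_{-n}\big)\qquad\text{for }\gamma\ge C_n .
\end{equation}
Here $d_n$ must not depend on the coefficients, while $C_n$ may depend on their $C^{d_n}$ norms. A function is negligible on a set of frequencies if its Fourier restriction to that set is negligible.

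Let $\theta$ be a smooth cutoff in $k/|\Gamma+i\tau|$, supported where $|k|\le4c_1|\Gamma+i\tau|$. Apply $\lambda^s\theta(\Gamma+i\tau)^{-1}$ to \eqref{lin} and test with $\lambda^s\theta(\psi,r)$. The terms that come from $\Gamma+\p_t$ control $\|\theta\bU\|_s^2$. By Poincar\'e's inequality, the other first-order terms are at most $C_0c_1\|\theta\bU\|_s^2$. Commutators and $\mathcal B$ contribute operators of order $s-1$. For small $c_1$ we obtain
\[
\|\theta\bU\|_s\lesssim\|F\|_s+\|\tilde\theta\bU\|_{s-1}+\|\bU\|_{-n},
\]
where $\tilde\theta=1$ near $\operatorname{supp}\theta$. By iteration, $\bU$ is negligible on $\{|k|\le3c_1|\Gamma+i\tau|\}$.

Now cut off $(\psi,r)$ smoothly to
\[
\mathcal C=\{k\ge c_1|\Gamma+i\tau|\},
\]
with the transition inside the negligible region. The result solves \eqref{lin} with a negligible source. The part with $k<0$ is treated by complex conjugation. \emph{In Steps 3 and 4 we may thus assume that the spectrum of $(\psi,r)$ lies in $\mathcal C$.} On this set $k\sim\lambda$ and $\nu\lambda\lesssim1$, so $\mathcal B$ has order zero. Frequencies outside a slightly larger set only give negligible terms, which we omit.

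\subsubsection*{Step 3 - Propagation at large vertical frequency}
By (A3), the set
\[
Z''=\{y:\ u_*(x,y)\in u_*(x,Z)\text{ for some }x\}
\]
is a compact subset of $Z'$. We shrink $Z'$ to a finite union of intervals around $Z''$, on which $|S|$ is bounded below. Let $I$ be one of these intervals. We treat the case $S>0$ on $I$. In the other case, replace $m$ by $-m$.

\begin{Lem}\label{prop}
\begin{enumerate}
\item[(a)] For $\chi\in C_c^\infty(I)$ and $0<\delta<1$, the function $\chi(\psi,\bU)$ is negligible on $\{\eps\lambda\ge\lambda^\delta\}\cup\{m\ge\lambda^\delta\}$.
\item[(b)] Let $I'\subset I$ be open and $0<\delta_1<\delta_2<1$. Suppose that $\chi(\psi,r)$ is negligible on $\{\lambda^{\delta_1}\le|m|\le\lambda^{\delta_2}\}$ for all $\chi\in C_c^\infty(I')$. Then it is negligible on $\{|m|\ge\lambda^{\delta_1}\}$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $0<a\le a'<1$, set
\[
\Lambda_0=\lambda^a+\eps\lambda,\qquad\Lambda=(m^2+\Lambda_0^2)^{1/2},\qquad\bV_\chi=(\Lambda\chi\psi,\chi r).
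\]
Let $H(\tau,k,m)$ be a weight with
\[
\lambda^{-C}\lesssim H\lesssim\lambda^C,\qquad|\p_{\tau,k}^\alpha\p_m^jH|\lesssim H\lambda^{-|\alpha|}\Lambda^{-j}.
\]
In the commutator expansion of such a multiplier with a coefficient, each order gains $\lambda^{-1}+\Lambda^{-1}\lesssim\lambda^{-a}$. Suppose that
\begin{equation}\label{mono}
\p_m\log H\ge M/\Lambda-C/\lambda\qquad\text{outside }\Sigma=\{\Lambda\le C\lambda^{a'}\}.
\end{equation}
We claim that if $M$ is large, depending only on $V_*$, then
\begin{equation}\label{esc}
\|H\bV_\chi\|_0\lesssim\|\mathbf 1_{\Sigma'}H\bV_{\tilde\chi}\|_1+\|F\|_{C}+\|\bU\|_{-n}\qquad\text{for every }n.
\end{equation}
Here $\tilde\chi=1$ near $\operatorname{supp}\chi$, the set $\Sigma'$ is $\Sigma$ with a larger constant, and the index on $F$ depends only on $H$.

To prove this, let $\omega=\nabla_\eps\cdot\G\nabla_\eps\psi$. Commuting $\D$ with $\nabla_\eps\cdot\G$ in \eqref{lin} gives
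\begin{equation}\label{vort}
\D\omega=p_1\p_x\bU+p_2\p_x\psi+p_3\bU+\nabla_\eps\cdot(\mathcal B'\bU+F'),\qquad\D r=-b\p_x\psi+\mathcal B''\bU+F'' .
\end{equation}
The $p_i$ are smooth, $|p_1|\le C_0$, and $\mathcal B',\mathcal B''$ have the form of $\mathcal B$. Set
\[
\mathbf Y_\chi=(\Lambda^{-1}\chi\omega,\chi r),\qquad \tn{f}^2=\gamma\|f\|_0^2+\|(\lambda/\Lambda)^{1/2}f\|_0^2,
\]
\[
\mathcal R=\tn{\lambda^{-a}H\bV_{\tilde\chi}}+\|\mathbf 1_{\Sigma'}H\bV_{\tilde\chi}\|_1+\|F\|_C .
\]
The cutoff $\chi$ commutes with $\D$. Moreover,
\[
H\D H^{-1}=\D+S\,k\,\p_m\log H
\]
up to an operator with symbol $O(1+\lambda^{1-a}/\Lambda)$. The same holds for $H/\Lambda$, which satisfies \eqref{mono} with $M-1$. By G\aa rding's inequality, the energy estimate for $H\mathbf Y_\chi$ therefore gains the weight $\gamma/2+C_0^{-1}M\lambda/\Lambda$, up to a term supported in $\Sigma'$. After the weights are applied, the right sides of \eqref{vort} act on $H\bV_\chi$ with symbols bounded by $C_0\lambda/\Lambda+C$. Derivatives of $\chi$ give terms that are smaller by a factor $1/\Lambda$. Consequently,
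\[
\tn{H\mathbf Y_\chi}\le(C_0M^{-1/2}+C\gamma^{-a})\tn{H\bV_\chi}+C\mathcal R .
\]
On $\mathcal C$ we have $m^2+\eps^2k^2\ge\Lambda^2/C_0$ when $\Lambda\ge2\lambda^a$. Since $\G$ is close to $I$, the definition of $\omega$ gives the elliptic estimate
\[
\tn{H\bV_\chi}\le C_0\tn{H\mathbf Y_\chi}+C\mathcal R .
\]
For large $M$ we conclude that $\tn{H\bV_\chi}\lesssim\mathcal R$. The weight $\lambda^{-a}H$ satisfies \eqref{mono} with the same $M$. Iterating with nested cutoffs proves \eqref{esc}.

Now let
\[
H_1=\exp\big(\operatorname{arsinh}(m/\Lambda_0)-\operatorname{arsinh}(m/\lambda)\big).
\]
This is a weight, with $\lambda^{-1}\lesssim H_1\lesssim\lambda$ and $\p_m\log H_1\ge1/\Lambda-1/\lambda$.

For (a), take $a=a'=\delta/4$ and use the two weights
\[
\lambda^{-n}(\Lambda_0/\lambda^a)^{M'}H_1^M,\qquad\lambda^{-n}H_1^{M'}.
\]
Both are $O(\lambda^{-n})$ on $\Sigma'$. For large $M'$, the first exceeds $\lambda^n$ where $\eps\lambda\ge\lambda^{\delta/2}$. The second exceeds $\lambda^n$ where $\eps\lambda\le\lambda^{\delta/2}$ and $m\ge\lambda^\delta$.

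For (b), take $a<\delta_1<a'<\delta_2$ and
\[
H=\lambda^nH_1^{M+1}\big(\Lambda/(\Lambda+\lambda^{a'})\big)^{M'}.
\]
Then \eqref{mono} holds, and $H\gtrsim\lambda^{n-M-1}$ for $|m|\ge\lambda^{\delta_2}$. The part of $\Sigma'$ where $|m|\ge\lambda^{\delta_1}$ is controlled by hypothesis, and the part where $\eps\lambda\ge\lambda^{\delta_1}$ by (a). On the rest, $H\lesssim\lambda^{-n}$ if $M'$ is large.
\end{proof}

\subsubsection*{Step 4 - Bypassing the critical layers}
Fix $\varsigma\in C_c^\infty(Z';[-1,1])$ with $\varsigma S\ge0$ and $|\varsigma|=1$ near $Z''$. Apply Proposition \ref{res} to the pairs $(x,c)$ with $c\in u_*(x,Z)$, and let $\delta_*$ be the resulting constant. We decrease $\delta_*$ so that $|u_*(x,y)-c|\ge2\delta_*$ for these pairs whenever $|\varsigma(y)|\ne1$. Let $Z_1$ be an open neighborhood of $Z$ on which $|\varsigma|=1$, and such that $u_*(x,Z_1)$ lies within $\delta_*/16$ of $u_*(x,Z)$.

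Given $c_2>0$, which will be fixed in Step 5, apply Proposition \ref{res} also to the pairs with $\Im c\ge c_2$ and $|c|\le2/c_1$. We take $\delta_0$ smaller than one sixteenth of the two perturbation thresholds.

To a point $P=(t_0,x_0,\tau,k)$ with $k\ge\frac12c_1|\Gamma+i\tau|$ we attach
\[
c=(i\Gamma-\tau)/k,\qquad\kappa=\eps k,\qquad\rho(P)=\operatorname{dist}\big(c,u_*(x_0,Z)\big).
\]
Let $\Theta=\{P:\ \rho(P)\le\delta_*/4\text{ or }\Im c\ge c_2\}$.

\begin{Lem}\label{Pen}
Let $\chi\in C_c^\infty(Z_1)$, and let $\theta$ be a symbol of order zero. Suppose that for $y\in Z_1$, every such point $P$ in the support of $\theta$ satisfies $\rho(P)\le\delta_*/5$ or $\Im c\ge2c_2$. Then $\Op(\theta)\chi r$ is negligible.
\end{Lem}

\begin{proof}
Let $\delta>0$ be small, depending only on the exponents $C_*$. By Lemma \ref{prop}(a), only frequencies with $\eps\lambda\lesssim\lambda^\delta$ matter.

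\emph{Freezing the coefficients.} For dyadic $h$, and for $P$ with $hk\sim1$ and $\kappa\lesssim h^{-\delta}$, set
\[
f_P(t',x',y)=e^{-i\sqrt h(\tau t'+kx')}f(t_0+\sqrt h\,t',x_0+\sqrt h\,x',y),
\]
where $(t',x')$ lies in the unit disc $\mathbb B$. Let $[f_P]_j$ be its norm in $L^2_y(H^{-j}(\mathbb B))$. By Plancherel's theorem,
\begin{equation}\label{window}
\int[f_P]_j^2\,dt_0\,dx_0\lesssim\big\|\langle\sqrt h\,(D_{t,x}-(\tau,k))\rangle^{-j}f\big\|_0^2 .
\end{equation}
Call a family $(f_P)$ negligible if, for every $n$ and some $j$, the quantity $(\sum_hh^{-2n}\int[f_P]_j^2\,dP)^{1/2}$ obeys the bound in \eqref{negl}. By \eqref{window}, negligible functions give negligible families, and so does $\bU_P$ multiplied by a factor that is $O(h^n)$ for all $n$.

Conversely, $f$ is a superposition of wave packets with coefficients $\langle f_P,\phi\rangle$, for a fixed $\phi\in C_c^\infty(\mathbb B)$. An operator in $\Psi^0$ is $O(h^n)$, for all $n$, on packets centered at a positive distance from the support of its symbol in the variables $(t,x,h\tau,hk)$; see \cite{CF}. Hence $\Op(\theta)f$ is negligible if $(f_P)$ is negligible on such a neighborhood of $\operatorname{supp}\theta$.

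Let $\pi$ be the first component of the bracket in \eqref{lin}, and set
\[
\bW=(\psi_P,\ \pi_P/(ik),\ \p_y\psi_P,\ r_P).
\]
In the new variables, $\p_x/(ik)=1+O(\sqrt h)$ and $\D/(ik)=w+O(\sqrt h)$, where $w=\bar u(t_0,x_0,y)-c$. Also $\eps\le\sqrt h$. Thus \eqref{lin} becomes
\begin{equation}\label{frozen}
\begin{pmatrix}W_1'-W_3\\W_2'-W_4-\kappa^2JwW_1\\JW_2-wW_3+w'W_1\\wW_4+bW_1\end{pmatrix}=\sqrt h\,\langle\kappa\rangle^2\mathcal A\bW+\text{negligible},\qquad W_1(\pm1)=0 .
\end{equation}
Here $J$ and $b$ are frozen at $(t_0,x_0)$. The operator $\mathcal A$ is a differential operator in $(t',x')$ only, of order at most four, with uniformly smooth coefficients.

\emph{The case $P\notin\Theta$.} Then $|w|\ge\delta_*/8$ on $Z_1$. For $|m|\gtrsim h^{-3\delta}$, let $a_j$ be the supremum of $|\langle\bW,e^{imy}\phi\rangle|$ over $\phi\in C_c^\infty(\mathbb B\times Z_1)$ with $\|\phi\|_{C^j}\le1$. Integrating by parts in $y$ and using the first two rows of \eqref{frozen} gains a factor $\langle\kappa\rangle^2/|m|\lesssim h^\delta$ for $W_1$ and $W_2$. The last two rows express $W_3,W_4$ through $W_1,W_2$ and the small right side. So $a_{j+4}\lesssim h^\delta a_j$ up to negligible terms. By iteration, $\chi\bW$ is negligible for $h^{-3\delta}\lesssim|m|\lesssim h^{-4\delta}$.

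\emph{The case $\rho(P)\le\delta_*/4$.} Let $\upsilon=h^{5\delta}$. We move \eqref{frozen} to the contour $y-i\upsilon\varsigma(y)$. On an interval $I$ with $S>0$, take $\chi_1,\chi_2\in C_c^\infty(I)$ with $\chi_1=1$ near $I\cap\operatorname{supp}\varsigma$ and $\chi_2=1$ near $\operatorname{supp}\chi_1$. Let $\Pi$ be the Fourier projection on $m\le1/\upsilon$. Multiply \eqref{frozen} by $\chi_1$. Then replace $\chi_1$ by $\Pi\chi_1$, each coefficient $a$ by $\Pi\chi_2a$, and $\bW$ by $\Pi\chi_2\bW$.

The projection changes the smooth functions by $O(h^n)$, for every $n$. It changes $\chi_2\bW$ by a negligible family, by Lemma \ref{prop}(a). The same holds for $\p_y(\chi_2W_1)$ and $\p_y(\chi_2W_2)$, by the first two rows of \eqref{frozen}. The residual of the new system is therefore negligible on $\R$.

This residual has spectrum in $m\le C/\upsilon$. A function with such a spectrum extends holomorphically to $\Im y<0$. By the $L^2$ bound for the Poisson maximal function, its $L^2$ norm on the contour is at most a constant times its norm on $\R$. So the residual is negligible on the contour as well. Over the set where $\chi_1=1$, we can divide by $\Pi\chi_1=1+O(\upsilon)$. We glue the new unknown and coefficients to the old ones by a cutoff that varies only where $\varsigma=0$ and $\chi_1=1$. This adds a negligible error.

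Doing this on every $I$, we obtain a solution $\widetilde\bW$ of a system of the form \eqref{frozen} along the whole contour. Its coefficient $w$ equals
\[
\bar u-c-i\upsilon\varsigma S+O(\upsilon^2).
\]
Eliminate $\widetilde W_3$ and $\widetilde W_4$, and put $\widetilde W_1=w\eta$, $\widetilde W_2=q$. This gives \eqref{TGp}, with $J$ and $b$ multiplied by $1-i\upsilon\varsigma'$. The coefficients form a $(\delta_*,\upsilon/C_0)$-perturbation. Proposition \ref{res}, read as an $L^2$ estimate, extends to Hilbert-valued functions. For small $\delta$ it yields, up to negligible terms,
\[
[\widetilde\bW]_{j+4}\lesssim\sqrt h\,(\langle\kappa\rangle/\upsilon)^{C_*+10}[\widetilde\bW]_j\lesssim h^{1/4}[\widetilde\bW]_j .
\]
By iteration, $\widetilde\bW$ is negligible.

For $\chi\in C_c^\infty(Z_1\cap I)$, consider $(\Pi\chi)(\Pi\chi_2\bW)$ on the line $\Im y=-\upsilon$. Over $\operatorname{supp}\chi$ this line is the contour. Elsewhere $\Pi\chi=O(h^n)$, by Taylor's formula. The product is thus negligible on the line, and so its Fourier transform on $\R$ is negligible for $|m|\le1/\upsilon$. On $\R$ it differs from $\chi\bW$ by a negligible family. Hence $\chi\bW$ is negligible for $|m|\le h^{-5\delta}$.

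\emph{The case $\Im c\ge c_2$.} The same iteration applies on the real interval, with no deformation. So $\bW$ is negligible.

\emph{Conclusion.} In all three cases $\chi\bW$ is negligible for $h^{-3\delta}\lesssim|m|\lesssim h^{-4\delta}$. Hence $\chi(\psi,r)$ is negligible on $\{\lambda^{3\delta}\le|m|\le\lambda^{4\delta}\}$, for every $\chi\in C_c^\infty(Z_1)$. By Lemma \ref{prop}(b), it is negligible on $\{|m|\ge\lambda^{3\delta}\}$. For $P\in\Theta$, the last two cases cover the remaining values of $m$. So $(\chi r)_P$ is negligible on $\Theta$, which proves the lemma.
\end{proof}

\subsubsection*{Step 5 - Conclusion}
\begin{proof}[Proof of Theorem \ref{linthm}]
Apply Lemma \ref{MH} with $\chi\in C_c^\infty(Z_1)$. Let $\sigma=\tau+\bar uk$, and let $\vartheta>0$ be small. Take for $\theta$ an even cutoff function of $\sigma/(\vartheta\lambda+\Gamma/\vartheta)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The symbol $e=(1-\theta)\Gamma/(\Gamma+i\sigma)$ has order zero, and
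\[
|e|\le\vartheta,\qquad 1=\Op(\theta)+\mathsf T\,\Op(e)+\Psi^{-1}.
\]
Therefore, with an absolute constant $C_1$,
\[
|\chi r|_{-3/2}\le\|\Op(\theta)\chi r\|_0+(C_1\vartheta+C\gamma^{-1/2})|r|_{-1/2}.
\]
For small $\vartheta$, the last term is absorbed in Lemma \ref{MH}.

At the points $P$ in the support of $\theta$ we have $|\bar u-\Re c|\le C_0\vartheta+2\Im c/\vartheta$. So Lemma \ref{Pen} applies with $c_2=\vartheta^2$, if $\vartheta$ is small. The choice of $\vartheta$ depends only on $V_*$. It fixes $c_2$, and then $\delta_0$ and $\delta$. Taking $n=1$ in \eqref{negl}, we obtain
\[
|\bU|_{-1/2}\lesssim\|F\|_d+\|\bU\|_{-1}.
\]
Finally, $\|\bU\|_{-1}\lesssim\gamma^{-1}|\bU|_{-1/2}$ because $\lambda^{-1}\equiv_{-1}0$. The theorem follows for large $\gamma$.
\end{proof}

\section{Nonlinear well-posedness and the hydrostatic limit}\label{secNL}

We assume \eqref{S} for $\kappa\in\mathcal K$. We prove that (b) implies (a) in Theorems \ref{main1} and \ref{main2}, together with \eqref{rate}. All constants are uniform in $\eps\in\mathcal E$. Under (S$_0$) alone, \eqref{EB} cannot serve as an approximation of (hEB), which is why we introduced $\nu$.

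\subsubsection*{Step 1 - Tame estimates and solvability}
Let $\mathcal M_s$ be one plus the $C^s$ norm of the coefficients of \eqref{lin}. We claim that there is $d'$ such that, for every integer $s\geq0$ and $\bU\in\mathcal H^\infty$,
\begin{equation}\label{tame}
\|\bU\|_s\le C_s\big(\|F\|_{s+d'}+\mathcal M_{s+d'}\|F\|_{d'}\big)\qquad\text{for }\gamma\ge\gamma_s .
\end{equation}
Here $C_s$ and $\gamma_s$ depend only on $s$ and $\mathcal M_{d'}$.

Apply $\nabla_\gamma^\alpha$ to \eqref{lin} for all $|\alpha|\le s$, and regard the results as one system for $\bU^{(s)}=(\nabla_\gamma^\alpha\bU)_{|\alpha|\le s}$. In the commutators, substitute $\p_x\psi=b^{-1}(f''-\D r)$. Terms in $\bU$ with at most $d+4$ derivatives on the coefficients then have the form $\mathcal B\bU^{(s)}$. We put all other terms in the source, and estimate them in $\mathcal H^d$ by interpolation. Since $d$ and $\delta_0$ do not depend on $\mathcal B$, Theorem \ref{linthm} gives
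\[
\|\bU\|_{s-1}\lesssim\|F\|_{s+d}+\mathcal M_{s+d'}\|F\|_0+\|\bU\|_{s-2}+\mathcal M_{s+d'}\|\bU\|_0 .
\]
The last two terms are absent for $s\le d+4$. Induction on $s$ proves \eqref{tame}, after enlarging $d'$.

For $\nu>0$ the problem is elliptic in $(t,x)$. Testing with $\lambda^{2s+2}(\psi,r)$ gives
\[
\|\bU\|_{s+2}\le C_{s,\nu,\gamma}\big(\|F\|_s+\|\bU\|_{-1}\big).
\]
For $\gamma$ large in terms of $\nu$, it is solvable by the Lax-Milgram theorem. Theorem \ref{linthm} gives $\|\bU\|_{d+2}\le C_{\nu,\gamma}\|F\|_d$, locally uniformly in $\gamma\ge C$, where sources are taken modulo divergence-free $F'$. By the method of continuity in $\gamma$, the problem is solvable for all $\gamma\ge C$. Now let $\nu\to0$. For $\nu=0$, $F\in\mathcal H^\infty$ and $\gamma\ge\gamma_s$, we obtain a solution that satisfies \eqref{tame}. It is unique if $s\ge d+2$.

\subsubsection*{Step 2 - Causality}
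For $\nu=0$, the function $e^{\gamma t}\bU$ solves the system with $\gamma=0$ and source $e^{\gamma t}F$. Fix a smooth source for the latter system, with compact support in time. For $\gamma\le\gamma'\le\gamma+1$, using the weight $e^{-\gamma t}+e^{-\gamma't}$ only adds a uniformly smooth function to $B_0$. For large $\gamma$, there is therefore a solution that lies in both weighted spaces. By uniqueness, the solution does not depend on $\gamma$, and so it is smooth in $(t,x)$. Letting $\gamma\to\infty$ in \eqref{tame} shows that it vanishes for $t<t_0$ if the source does.

\subsubsection*{Step 3 - The linearized equations}
Write $u=\p_z\psi$, $v=-\p_x\psi$ and $\omega=\Delta_\eps\psi:=(\p_z^2+\eps^2\p_x^2)\psi$, with $\psi=0$ on the walls. The maps $\omega\mapsto\psi$ and $\omega\mapsto u$ are bounded on every $H^s$, uniformly in $\eps$. Since the flux vanishes, \eqref{EB} is equivalent to
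\[
\mathcal N_\eps(Y):=(\p_t+u\p_x+v\p_z)Y-(\p_x\varrho,0)=0,\qquad Y=(\omega,\varrho).
\]

\begin{Prop}\label{linprop}
There are $\delta_1>0$ and $\ell_0$, and for every $R$ there is $T_R>0$, with the following property. Let $T\le T_R$, and let $\bar Y$ be smooth on $\overline Q_T$, with $\|(\bar\psi,\bar\varrho)\|_{C^5}\le R$ and $\|\bar V(0)-V_*\|_{C^3}\le\delta_1$. Then the problem $\mathcal N_\eps'(\bar Y)Y=F$, $Y(0)=Y_0$, with $F$ and $Y_0$ smooth, has a unique smooth solution. It satisfies
\[
\|Y\|_{H^s}\le C_s\big(\|(F,Y_0)\|_{H^{s+\ell_0}}+\|\bar Y\|_{H^{s+\ell_0}}\|(F,Y_0)\|_{H^{\ell_0}}\big),
\]
where $C_s$ depends on $s$, $R$, $T$ and $\|\bar Y\|_{H^{\ell_0}}$.
\end{Prop}

\begin{proof}
With $\bar D=\p_t+\bar u\p_x+\bar v\p_z$, the equations read
\begin{gather*}
\p_z(\bar D\psi_z-\bar u_z\psi_x+\bar u_x\psi_z)+\eps^2\p_x(\bar D\psi_x-\bar v_x\psi_z+\bar v_z\psi_x)-\varrho_x=F_1,\\
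\bar D\varrho-\bar\varrho_z\psi_x+\bar\varrho_x\psi_z=F_2 .
\end{gather*}
We use semi-Lagrangian coordinates, as in \cite{Br,BD,Fr}. Let $\bar Dy=0$ with $y=z$ at $t=0$. For short times this can be inverted as $z=\mathsf z(t,x,y)$. Put $J=\mathsf z_y$, $r=J\varrho$ and $b=-J\bar\varrho_z$. Then $\bar D$ becomes $\p_t+\bar u\p_x$, and $J\varrho_x$ becomes $\p_xr-\p_y(\mathsf z_x\varrho)$. After multiplication by $J$, we obtain \eqref{lin} with $\gamma=\nu=0$ and
\[
\G=\begin{pmatrix}(1+\eps^2\mathsf z_x^2)/J&-\eps\mathsf z_x\\-\eps\mathsf z_x&J\end{pmatrix}.
\]
The source $JF_1$ is written as the $y$-derivative of its primitive. Extend the coefficients to $t\in\R$ by applying a Seeley extension, scaled to $[0,T]$, to $B_0$ and to the differences in \eqref{close}. For $\delta_1$ and $T_R$ small, \eqref{close} holds.

Suppose first that $Y_0=0$ and that $F$ vanishes to high order at $t=0$. Extend $F$ by zero to $t<0$, and with compact support to $t>T$. Steps 1 and 2 give a solution that vanishes for $t<0$, with tame bounds on its derivatives in $(t,x)$. They also give uniqueness on $[0,T]$, since any solution can be extended beyond $T$ with compact support.

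For the derivatives in $y$, use \eqref{vort} and the $y$-derivative of its second equation. They form a linear transport system along $\p_t+\bar u\p_x$ for the pair $(\nabla_\eps\cdot\G\nabla_\eps\psi,\p_yr)$. Apart from derivatives of $F$, its source contains only $(\psi,\bU)$ and $\p_x(\psi,\bU)$. This pair and $\p_x\bU$ determine $\p_y\bU$. Integration along characteristics thus trades each $y$-derivative for one derivative in $(t,x)$. Induction gives the tame estimate in $H^s(Q_T)$.

In general, the equations determine each $\p_t^jY(0)$, tamely and at the cost of $j$ space derivatives. Subtracting a Sobolev lifting of the first $s+d'+1$ traces reduces the problem to the previous case.
\end{proof}

\subsubsection*{Step 4 - Nash-Moser and conclusion}
We use Hamilton's theorem \cite[Theorems II.3.1.1 and III.1.1.1]{Ha}. It concerns a smooth tame map between tame Fr\'echet spaces. If the derivative is invertible throughout an open set, with a continuous and tame family of inverses, then the map has smooth tame local inverses there. We apply it to
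\[
Y\longmapsto\big(\mathcal N_\eps(Y),Y(0)\big)
\]
on smooth functions with values in $\ell^\infty(\mathcal E)$. These are the families that are bounded in every $C^n$, so all conclusions are uniform in $\eps$.

By Borel's lemma there is such a family $Y^a$ on $\overline Q_1$, with datum $V_*$, whose residual $F^a=\mathcal N_\eps(Y^a)$ is flat at $t=0$. For suitable $R$ and $T_0\le T_R$, Proposition \ref{linprop} verifies Hamilton's hypothesis near $Y^a$ on $\overline Q_{T_0}$.

Let $\theta\in C_c^\infty(\R)$ equal $1$ on $[0,1]$. Then $(1-\theta(t/T))F^a$ vanishes on $[0,T]$ and tends to $F^a$ in $C^\infty$ as $T\to0$. Fix a small $T$. The local inverse gives solutions on $[0,T]$ for all smooth data in an $H^{s_0}$ neighborhood of $V_*$. Its tameness gives the uniform bounds, with a fixed loss $\ell$.

Since $\mathcal N_\eps$ is quadratic,
\begin{equation}\label{mid}
\mathcal N_\eps(Y^1)-\mathcal N_\eps(Y^2)=\mathcal N_\eps'\big(\tfrac12(Y^1+Y^2)\big)(Y^1-Y^2).
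\end{equation}
Proposition \ref{linprop} now gives the Lipschitz bound, and density extends the solution map to Sobolev data. By approximation, the linear estimate also holds for finitely smooth backgrounds. So \eqref{mid} gives uniqueness in $H^{s_0}$ for short times, if $s_0$ is large. For small $T$, the constructed solutions stay $\delta_1$-close to $V_*$ in $C^3$. The uniqueness argument can thus be restarted at any time in $[0,T)$.

Finally, let $\mathcal E=[0,1]$, and let $\psi^0$ be the stream function of $V^0$. Then $\mathcal N_\eps(\Delta_\eps\psi^0,\varrho^0)=O(\eps^2)$, with a fixed loss of derivatives. Identity \eqref{mid} and Proposition \ref{linprop} give \eqref{rate}. \qed

\section{Necessity of the spectral conditions}\label{secNec}

\begin{Prop}\label{nec}
Let $V_1$ be any smooth datum whose column at some $x_0$ has a growing mode $(c,\kappa)$. Then uniform bounds fail near $V_1$ for $\mathcal E=[0,1]$. If $\kappa=0$, they also fail for $\mathcal E=\{0\}$.
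\end{Prop}

\begin{proof}
Suppose that they hold, with loss $\ell$. Let $k\to\infty$ through the integers, and set $h=1/k$ and $\eps=\kappa h$. The linearized operator of the column is
\[
\mathcal L_\kappa(\omega,\varrho)=i\big(-U\omega+U''\psi+\varrho,\ -U\varrho-N^2\psi\big),\qquad\psi''-\kappa^2\psi=\omega,\quad\psi(\pm1)=0 .
\]
It has the eigenvalue $-ic$. Its adjoint is the sum of a triangular multiplication operator with imaginary diagonal and an operator that gains two derivatives. The resolvent of $\mathcal L_\kappa^*$ is therefore meromorphic in the right half-plane, on every $H^j(-1,1)$. It has a pole at $\mu_0=i\bar c$, with $\Re\mu_0>0$ and a smooth eigenfunction $\Phi_0$.

Fix a nonzero bump function $\chi$, and put
\[
\Psi=e^{ikx}\chi(x')\Phi_0(z),\qquad x'=(x-x_0)/\sqrt h .
\]
Let $s$ be large. Add $h^{s+\ell}\Re\Psi$ to the pair $(\omega,\varrho)$ of $V_1$. The resulting data are bounded in $H^{s+\ell}$ and converge to $V_1$ in $H^{s_0}$. The corresponding solutions $Y=(\omega,\varrho)$ are thus bounded in $H^{s-2}(Q_T)$.

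Write $Y=Y^\flat+Y^\sharp$, where $Y^\flat$ contains the horizontal frequencies of modulus at most $k/4$. Then $Y^\sharp=O(h^{s-2})$ in $L^2(Q_T)$. With $\mathcal N_\eps'(Y^\flat)=\p_t-\mathcal L$, we have
\begin{equation}\label{high}
(\p_t-\mathcal L)Y^\sharp=-\mathcal N_\eps(Y^\flat)+O_{L^2}(h^{2s-10}).
\end{equation}
The term $\mathcal N_\eps(Y^\flat)$ has frequencies of modulus at most $k/2$.

We construct an approximate solution of the adjoint equation. Let $t'=t/h$, and let $h\mathcal L^*$ act on functions $e^{ikx}\Phi(t',x',z)$. Expand its coefficients by Taylor's formula at $(0,x_0)$, and expand the symbol of $\Delta_\eps^{-1}$ at the frequency $k$. We obtain
\[
h\mathcal L^*\sim\mathcal L_\kappa^*+\sum_{j\ge1}h^{j/2}\mathcal L_j .
\]
Each $\mathcal L_j$ is polynomial in $(t',x',\p_{x'})$ and loses at most one derivative in $z$. Any fixed number of these operators is bounded uniformly in $h$, if $s$ is large.

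Since $\mu_0$ is a pole of the resolvent, the equation $(\p_{t'}+\mathcal L_\kappa^*)\Phi=t'^je^{-\mu_0t'}f$ has the solution
\[
\Phi=(-1)^jj!\operatorname*{Res}_{\mu=\mu_0}\frac{e^{-\mu t'}(\mathcal L_\kappa^*-\mu)^{-1}f}{(\mu-\mu_0)^{j+1}},
\]
which is again $e^{-\mu_0t'}$ times a polynomial in $t'$. We can therefore correct $e^{-\mu_0t/h}\Psi$ order by order. After finitely many steps we have a function $\Phi^h$ with
\[
\|\Phi^h(0)-\Psi\|_{L^2}=o(\|\Psi\|_{L^2}),\qquad\|(\p_t+\mathcal L^*)\Phi^h\|_{L^2(Q_T)}=O(h^{\ell+3}).
\]
Both $\Phi^h(T)$ and the part of $\Phi^h$ at frequencies of modulus at most $k/2$ are $O(h^n)$ for every $n$. Pairing \eqref{high} with $\Phi^h$ gives
\[
h^{s+\ell+1/2}\lesssim|\langle Y^\sharp(0),\Phi^h(0)\rangle|\lesssim h^{s+\ell+1}+h^{2s-10}.
\]
For large $s$, this is impossible as $h\to0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
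Uniform bounds near $V_*$ give uniform bounds near every nearby smooth datum. So (a) implies (c), by Proposition \ref{nec}. Next, (c) implies (b) by Proposition \ref{neutral}, since the perturbation there can be realized by adding a function of $z$ to $\varrho_*$. Section \ref{secNL} shows that (b) implies (a) and \eqref{rate}.
\end{proof}

\appendix
\section{Stable and unstable stratifications of the Couette flow}\label{app}

We prove Theorem \ref{main3}, with $U(z)=z$ and $Z'=(-1,1)$. The description of neutral modes by a single Frobenius exponent is due to Miles \cite{Mi}, and related stability criteria are given in \cite{HM}. The Couette flow with a quadratic $N^2$ is a classical example, see \cite{Hu}.

\begin{proof}[Proof of Theorem \ref{main3}(i)]
Let $N^2$ be smooth, even and nondecreasing in $|z|$, with $N^2=R$ for $|z|\le1-\delta$ and $N^2(\pm1)=1$. The flow is admissible with $Z=\{N^2\le1/4\}$. We check \eqref{S} for all $\kappa$.

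Suppose that $E(c,\kappa)=0$ with $c\in Z$. Since $\eta$ vanishes at both walls, it is a multiple of a real solution on each side of $c$. By \eqref{jump}, $\xi_1$ is an eigenvector of $M_1$, with a real eigenvalue $\beta\in(-1/2,1/2)$. Let $s=|z-c|$, on the side of the farther wall. There $\eta$ is a multiple of $s^{\beta-1/2}g(s)$, where $g(0)=1$, $g'$ is bounded, and
\[
(s^{1+2\beta}g')'=s^{1+2\beta}\Big(\kappa^2+\frac{N^2(c)-N^2(z)}{s^2}\Big)g .
\]
The bracket is nonnegative until $z$ comes within $\delta$ of that wall. So $g>0$ and $g'\ge0$ up to that point. In the last layer the bracket is at least $-4$. For small $\delta$, Sturm comparison shows that $g$ does not vanish at the wall, a contradiction.

By Howard's semicircle theorem \cite{Ho}, growing modes satisfy $|c|\le1$. They cannot approach a real point $c_0\notin Z$, whatever $\kappa$ is. Indeed, let $\zeta=(z-\Re c)/\Im c$, and take $\mu$ from Lemma \ref{MH}. Test the equation for $q'$ in \eqref{TG} with $\mu(\zeta)\eta$, and take the real part. We find that the integral of a quadratic form in $(\eta,\eta')$ vanishes. This form is positive definite wherever $|\varpi(\zeta)|^2<4N^2$. By \eqref{small}, this holds for $z$ near $c_0$, where $4N^2>1$. It also holds for the other values of $z$, since there $|\zeta|\to\infty$ as $c\to c_0$.

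For bounded $\kappa$, growing modes cannot approach $Z$ either, because $E$ is continuous and has no zero on $Z$. They thus stay in a compact subset of the upper half-plane. By Rouch\'e's theorem, their number does not depend on $\kappa$. For large $\kappa$ it is zero, by the previous paragraph and the last assertion of Proposition \ref{res}. Theorems \ref{main1} and \ref{main2} now apply.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}(ii)]
Let $N^2=\frac14+9z^2$ and $Z=\{0\}$. Since $\Ri\ge1/4$, there are no growing modes. For $c=0$ and $0\le\kappa<3$, the function $\varphi=z\eta$ solves
\[
\varphi''+\Big(\frac1{4z^2}+a^2\Big)\varphi=0,\qquad a=\sqrt{9-\kappa^2}.
\]
A basis of solutions is $z^{1/2}J_0(az)$, $z^{1/2}Y_0(az)$, continued below the origin. The Bessel functions satisfy $J_0(-a)=J_0(a)$ and $Y_0(e^{-i\pi}a)=Y_0(a)-2iJ_0(a)$. Hence $E(0,\kappa)$ is a nonzero multiple of $J_0(a)^2$.

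We have $J_0(3)<0<J_0(0)$. So (S$_0$) holds, while $E(0,\kappa_0)=0$ for some $\kappa_0\in(0,3)$. By Theorem \ref{main1}, the system (hEB) is well-posed near every smooth datum in a neighborhood of this flow. By Proposition \ref{neutral}, this neighborhood contains shear flows with a growing mode at $\kappa_0$. The mode persists under small perturbations of the column and of $\kappa_0$, by Rouch\'e's theorem. All the perturbed data are admissible, because their shear does not vanish and $\Ri>1/4$ on the walls. By Proposition \ref{nec}, the hydrostatic limit fails near each of them.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCZD} R. Bianchini, M. Coti Zelati, M. Dolce, \emph{Linear inviscid damping for shear flows near Couette in the 2D stably stratified regime}, arXiv:2005.09058.
\bibitem{BCZE} R. Bianchini, M. Coti Zelati, L. Ertzbischoff, \emph{Ill-posedness of the hydrostatic Euler-Boussinesq equations and failure of hydrostatic limit}, arXiv:2403.17857.
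\bibitem{BD} R. Bianchini, V. Duch\^ene, \emph{On the hydrostatic limit of stably stratified fluids with isopycnal diffusivity}, Comm. Partial Differential Equations 49 (2024).
\bibitem{BB} J. R. Booker, F. P. Bretherton, \emph{The critical layer for internal gravity waves in a shear flow}, J. Fluid Mech. 27 (1967).
\bibitem{Br} Y. Brenier, \emph{Homogeneous hydrostatic flows with convex velocity profiles}, Nonlinearity 12 (1999).
\bibitem{CF} A. C\'ordoba, C. Fefferman, \emph{Wave packets and Fourier integral operators}, Comm. Partial Differential Equations 3 (1978).
\bibitem{CZN} M. Coti Zelati, M. Nualart, \emph{Limiting absorption principles and linear inviscid damping in the Euler-Boussinesq system in the periodic channel}, arXiv:2309.08445.
\bibitem{DLS} B. Desjardins, D. Lannes, J.-C. Saut, \emph{Normal mode decomposition and dispersive and nonlinear mixing in stratified fluids}, Water Waves 3 (2021).
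\bibitem{DZ} S. Dyatlov, M. Zworski, \emph{Microlocal analysis of forced waves}, Pure Appl. Anal. 1 (2019).
\bibitem{EN} A. Enciso, M. Nualart, \emph{Linear inviscid damping for stably stratified Boussinesq flows}, arXiv:2510.27278.
\bibitem{Fr} T. Fradin, \emph{Well-posedness of the Euler equations in a stably stratified ocean in isopycnal coordinates}, arXiv:2406.13263.
\bibitem{Gr} E. Grenier, \emph{On the derivation of homogeneous hydrostatic equations}, M2AN Math. Model. Numer. Anal. 33 (1999).
\bibitem{Ha} R. S. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. 7 (1982).
\bibitem{HKN} D. Han-Kwan, T. T. Nguyen, \emph{Ill-posedness of the hydrostatic Euler and singular Vlasov equations}, Arch. Ration. Mech. Anal. 221 (2016).
\bibitem{HKR} D. Han-Kwan, F. Rousset, \emph{Quasineutral limit for Vlasov-Poisson with Penrose stable data}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
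\bibitem{HM} M. Hirota, P. J. Morrison, \emph{Stability boundaries and sufficient stability conditions for stably stratified, monotonic shear flows}, Phys. Lett. A 380 (2016).
\bibitem{Ho} L. N. Howard, \emph{Note on a paper of John W. Miles}, J. Fluid Mech. 10 (1961).
\bibitem{Hu} H. E. Huppert, \emph{On Howard's technique for perturbing neutral solutions of the Taylor-Goldstein equation}, J. Fluid Mech. 57 (1973).
\bibitem{KTVZ} I. Kukavica, R. Temam, V. Vicol, M. Ziane, \emph{Local existence and uniqueness for the hydrostatic Euler equations on a bounded domain}, J. Differential Equations 250 (2011).
\bibitem{Lin} C. C. Lin, \emph{The theory of hydrodynamic stability}, Cambridge University Press, 1955.
\bibitem{LD} F. Luo, Z. Du, \emph{Exact lattice resonances and a sharp second Picard obstruction for the two-dimensional inviscid primitive equations}, arXiv:2610.22853.
\bibitem{MW} N. Masmoudi, T. K. Wong, \emph{On the $H^s$ theory of hydrostatic Euler equations}, Arch. Ration. Mech. Anal. 204 (2012).
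\bibitem{Me} G. M\'etivier, \emph{Remarks on the well-posedness of the nonlinear Cauchy problem}, Contemp. Math. 368 (2005).
\bibitem{Mi} J. W. Miles, \emph{On the stability of heterogeneous shear flows}, J. Fluid Mech. 10 (1961).
\bibitem{Re} M. Renardy, \emph{Ill-posedness of the hydrostatic Euler and Navier-Stokes equations}, Arch. Ration. Mech. Anal. 194 (2009).
\end{thebibliography}

\end{document}
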